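# ON DISSECTIONS WHOSE CUTS ARE CONTINUOUSLY DIFFERENTIABLE

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that any two polytopes of equal volume, for instance a regular tetrahedron and a cube, are equidecomposable by cuts along finitely many $C^1$ hypersurfaces. The Dehn invariant is therefore no obstruction to such dissections. We determine exactly when translations alone suffice, and show that in this criterion $C^1$ cannot be replaced by $C^2$. As an illustration we treat the Platonic and Archimedean solids.

## 0. Introduction

No finite set of plane cuts turns a regular tetrahedron into a cube. This is Dehn's answer [Deh] to Hilbert's third problem, and the obstruction lies in the dihedral angles. In the basis of angles found by Conway, Radin and Sadun [CRS], the tetrahedron and icosahedron of unit edge have Dehn invariants
$$-12\langle 3\rangle_2\quad\hbox{and}\quad 60\langle 3\rangle_5, \tag{1}$$
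while that of a cube is zero. Sydler [Syd] showed that volume is the only other obstruction. In this paper we show that Dehn's obstruction disappears when the cuts may bend, even though each must keep a continuously turning tangent plane.

To be precise, fix $n\ge3$. A "polytope" is a finite union of $n$-simplices in $\mathbb R^n$. A "$C^k$ cut" is a compact subset of an embedded $C^k$ hypersurface. A "piece" is a bounded open set whose boundary is covered by finitely many cuts; it need not be connected. Polytopes $A$ and $B$ are "$C^k$-equidecomposable" if there are finitely many disjoint pieces $A_i$ and motions $g_i$ such that the $g_iA_i$ are disjoint and, apart from finitely many cuts,
$$A=\bigcup A_i,\qquad B=\bigcup g_iA_i. \tag{2}$$
Our main result is

**Theorem 1.** Any two polytopes of equal volume in $\mathbb R^n$ are $C^1$-equidecomposable. The motions can be taken to be translations and point reflections. Alternatively, they can all be taken to preserve orientation.

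For a unit vector $\xi$, let $\sigma_\xi(A)$ be the area of the part of $\partial A$ with outer normal $\xi$, minus the area of the part with outer normal $-\xi$.

**Theorem 2.** Polytopes $A$ and $B$ are $C^1$-equidecomposable by translations if and only if they have equal volume and $\sigma_\xi(A)=\sigma_\xi(B)$ for all $\xi$.

For plane cuts and translations there are Hadwiger invariants attached to the faces of every positive dimension. Theorem 2 says that all those of codimension at least two are lost. In three dimensions one more derivative restores them.

**Theorem 3.** If two polyhedra in $\mathbb R^3$ are $C^2$-equidecomposable by translations, then they are equidecomposable by translations with plane cuts. A regular tetrahedron and a cube are not $C^2$-equidecomposable by translations and point reflections.

Curved cuts were studied by Dubins, Hirsch and Karush [DHK], who showed that a disc cannot be squared with Jordan domains. Laczkovich [Lac] proved that polytopes of equal volume are equidecomposable if arbitrary sets are allowed as pieces. The pieces were made measurable in [GMP] and Borel in [MU]; see also [UVW]. The closest result to ours is that of Máthé, Noel and Pikhurko [MNP], whose pieces have boundaries of Minkowski dimension at most $n-\zeta$ for a small $\zeta>0$. Those theorems apply to sets far more general than polytopes, and they discard no points. They do not give boundaries of finite area, or boundaries with tangent planes.

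Our proof starts from the exhaustion of a tetrahedron in Euclid XII.3, which uses infinitely many cuts and motions. We arrange for the fragments to become flatter as they become smaller. We then lay them out, far apart, along finitely many $C^1$ hypersurfaces, and replace each tiny translation by a long walk in a fixed finite set of translations. The use of bounded integer flows to build equidecompositions comes from [MU].

## 1. Step functions and the reduction to one polytope.

A "$C^k$ step function" is a bounded, compactly supported function $\mathbb R^n\to\mathbb Z$ that is locally constant off finitely many $C^k$ cuts. Except in Section 2, functions that agree almost everywhere are identified. We write $[A]$ for the indicator function of $A$, $\tau_t$ for translation by $t$, and $\Psi_a$ for dilation by $a$, so that $\Psi_a[A]=[aA]$.

**Theorem 4.** Let $G$ be a group of motions containing the translations. If
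$$[A]-[B]=\sum_i(1-g_i)F_i \tag{3}$$
for finitely many $g_i\in G$ and $C^1$ step functions $F_i$, then $A$ and $B$ are $C^1$-equidecomposable under $G$.

*Proof.* This is Zylev's cancellation argument [Zyl]. Write $\sim$ for equidecomposability and $+$ for disjoint union. Express each $F_i$ as a signed sum of pieces $C_m$ of volume less than ${1\over2}\mathrm{vol}\,A$. Taking a common refinement in (3) gives $A+\sum C_m\sim B+\sum C_m$.

It is therefore enough to cancel $C$ from $X+C\sim Y+C$ when $2\,\mathrm{vol}\,C<\mathrm{vol}\,X$. There is a piece $Z$ containing $C'\sim C$ and $C''\sim C$, with $Z\setminus C'\sim X$ and $Z\setminus C''\sim Y$. The set $Z\setminus(C'\cup C'')$ has larger volume than $C$, so by using a fine cubical grid we find in it some $C'''\sim C$. Exchanging $C'''$ with $C'$, and then with $C''$, gives $Z\setminus C'\sim Z\setminus C'''\sim Z\setminus C''$. ∎

Call a function "removable" if it is a finite sum of terms $(1-\tau_t)F$, with each $F$ a $C^1$ step function. Put
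$$D=\prod_{k=n-1}^{2n+1}(\Psi_2-2^k). \tag{4}$$
Sections 2 to 4 prove the following.

**Theorem 5.** For every convex polytope $K_0$, the function $D[K_0]$ is removable.

*Proof of Theorems 1 and 2.* Let $\mathcal T$ be the group of integer combinations of polytopes, modulo null sets and translations. We use the structure theorem of Jessen and Thorup [JT] and Sah [Sah]. It says that $\mathcal T=\mathcal T_1\oplus\cdots\oplus\mathcal T_n$, where $\mathcal T_k$ is a rational vector space on which $\Psi_2$ acts as $2^k$. The component in $\mathcal T_n$ vanishes exactly when the volume does, and the component in $\mathcal T_{n-1}$ exactly when all the $\sigma_\xi$ do.

Suppose $x\in\mathcal T$ has zero volume and all $\sigma_\xi(x)=0$. Then $x$ lies in $\mathcal T_1\oplus\cdots\oplus\mathcal T_{n-2}$, on which $D$ is invertible. So $x=Df$ for a signed sum $f$ of convex polytopes, and by Theorem 5 every representative of $x$ is removable. With Theorem 4 this proves sufficiency in Theorem 2.

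For necessity let $F$ be a $C^1$ step function. At almost every point of its cuts, all the cuts through that point have the same tangent hyperplane. Integrate the jump $F(x-0\xi)-F(x+0\xi)$ over the points $x$ at which this hyperplane is parallel to $\xi^\perp$. The result does not depend on the choice of cuts, is additive and translation invariant, and extends $\sigma_\xi$.

For Theorem 1 write $[A]-[B]=2z$ in $\mathcal T$, and let $\iota$ be reflection in the origin. Then
$$2z=(z+\iota z)+(1-\iota)z. \tag{5}$$
The first term has zero volume and zero $\sigma_\xi$, so it is removable, and Theorem 4 applies. Every polytope is equidecomposable with its mirror image by plane cuts and orientation-preserving motions [Sah]. Applying this to the second term gives the last assertion. ∎

## 2. Caps, the Flattening Theorem, and Euclid's dissection.

The exhaustion has to stay inside a finitely generated group of translations, so we replace Euclid's ratio $1/2$ by an algebraic integer. Put
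$$r=3n+3,\qquad Q=3^r,\qquad N=Q^{r-1}, \tag{6}$$
and let $\lambda$ be the positive root of
$$\lambda^r+N\lambda=1. \tag{7}$$
Then $N<1/\lambda<N+1$.

Let $\mathcal G$ consist of the vectors $\pm\lambda^iv$, where $0\le i<r$ and $v$ is a vertex of $K_0$ or a standard basis vector. Let $M$ be the group they generate. It satisfies $\lambda M\subset M$ and is dense in $\mathbb R^n$. The "length" of $t\in M$ is the least number of elements of $\mathcal G$ with sum $t$. Every root of $X^r+NX-1$ has modulus less than $2Q$, so
$$\mathrm{length}(\lambda^kt)=O\big((2Q)^k\,\mathrm{length}(t)\big). \tag{8}$$
Here and below, implied constants depend only on $n$ and $K_0$.

In this section $K,K',Z$ denote nonempty convex polytopes of any dimension with vertices in $M$, and null sets are not neglected. The integer combinations of the functions $[K]$ form a commutative ring with $[K][K']=[K+K']$; see [McM] and [PK]. Its identity is $[\{0\}]$, and $\tau_t$ is multiplication by $[\{t\}]$. Let $J$ be the ideal generated by the elements $[\{t\}]-1$ for $t\in M$. Let $R$ be the set of finite sums of nonnegative powers of $\lambda$, with repetitions and the empty sum allowed.

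We need the standard fact that
$$\prod_{i=0}^n([a_iK]-1)\in J\qquad(a_0,\dots,a_n\in R). \tag{9}$$
By triangulation and inclusion-exclusion we may suppose that $K$ is a simplex, with vertices $v_0,\dots,v_k$. We may also suppose all $a_i>0$. Expanding $\prod_{i\le k}([a_iK]-[\{a_iv_i\}])$ gives the indicator function of the set of points $\sum x_iv_i$ with $\sum x_i=\sum_{i\le k} a_i$ and $0\le x_i<a_i$ for all $i$. This set is empty, and (9) follows.

A "cap" is a difference $c=[K]-[K']$. Its "spread" $U(c)$ is the closure of the set of unit vectors at which the support functions $h_K$ and $h_{K'}$ differ. For a closed set $U$, the integer combinations of caps with spread in $U$ form an ideal $I_U$, because $h_{K+Z}=h_K+h_Z$. Both $I_U$ and $J$ are preserved by $\Psi_a$ for $a\in R$, where $\Psi_0[K]=1$.

The next result is a polyhedral form of the microlocal cut-off of [KS].

**Theorem 6 (The Flattening Theorem).** Let $c$ be a cap with spread $U$, and let $\delta>0$. Modulo $JI_U$, $c$ is a signed sum of caps whose spreads lie in $U$ and have diameter less than $\delta$.

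*Proof.* Choose $Z$ between the balls of radii $\rho$ and $\rho+1$ about the origin, with $\rho$ large. By (9), $([Z]-1)^{n+1}\in J$. So modulo $JI_U$, $c$ is an integer combination of the caps $c[kZ]$ with $1\le k\le n+1$. Write one of them as $[K_1]-[K_2]$. Both polytopes lie between balls of radii $k\rho-C$ and $k\rho+C$, where $C$ is independent of $\rho$.

Adjoin the vertices of $K_2$ to $K_1$ one at a time, taking convex hulls. Adjoining $v$ changes the support function at $\xi$ only if
$$h_{K_2}(\xi)\ge\xi\cdot v>h_{K_1}(\xi)\ge k\rho-C. \tag{10}$$
Such a $\xi$ lies in $U$, and makes an angle $O(\sqrt{C/\rho})$ with $v$. Hence $[\mathrm{conv}(K_1\cup K_2)]-[K_1]$ is a sum of caps of the required kind. Exchange $K_1$ and $K_2$ and subtract. ∎

Euclid cuts a tetrahedron into prisms and two tetrahedra of half the size. What matters for us is that the number of small copies grows more slowly than their areas shrink. To generalize this, put
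$$E=\Big\{\sum_{i<r}\beta_i\lambda^i:\ \beta_i\in\mathbb Z_{\ge0},\ \sum\beta_i\le n-2\Big\},\qquad W=(4nN)^{n-2}. \tag{11}$$
The "bodies" of a cap $c$ are the elements $\Psi_aDc$ with $a\in E$. One of them is $Dc$.

**Theorem 7.** Let $c$ be a cap with spread $U$. Modulo $JI_U$, each body of $c$ is a signed sum of at most $W$ terms $\Psi_\lambda y'$, with each $y'$ a body of $c$.

*Proof.* For $p:R\to I_U/JI_U$ write $\Delta_bp(a)=p(a+b)-p(a)$. Say that $p$ has degree at most $k$ if all its $(k+1)$-fold differences vanish.

First take $p(a)=\Psi_ac$. Put $u_i=[b_iK]-1$ and $u_i'=[b_iK']-1$ for $1\le i\le 2n+2$. Then $\Delta_{b_1}\cdots\Delta_{b_{2n+2}}p(a)$ is represented by
$$([aK]-[aK'])\prod_iu_i+[aK']\sum_k(u_k-u_k')\prod_{i<k}u_i'\prod_{i>k}u_i. \tag{12}$$
Each term has a factor in $I_U$, together with $n+1$ further factors that are all primed or all unprimed. By (9) it lies in $JI_U$. So $p$ has degree at most $2n+1$.

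If $p$ has degree at most $k$, its $k$-fold differences are constant and additive in each increment. Hence $p(2a)-2^kp(a)$ has degree at most $k-1$. Applying the factors of $D$ in decreasing order, we find that $q(a)=\Psi_aDc$ has degree at most $n-2$.

By (7), each $a\in E$ equals $\sum_{i<r}b_i\lambda^{i+1}$ for nonnegative integers $b_i$ with sum $b\le(n-2)(N+1)$. Newton's formula gives
$$q(a)=\sum_{\sum\beta_i\le n-2}\ \prod_i\binom{b_i}{\beta_i}\Delta_{\lambda^{i+1}}^{\beta_i}\ q(0). \tag{13}$$
This is a signed sum of values $q(\lambda a')$ with $a'\in E$. Their number is at most $\sum_{k\le n-2}2^k\binom bk\le(1+2b)^{n-2}\le W$. ∎

## 3. Slivers.

Caps of small spread may have very many facets, too many to fit on a fixed number of cuts. We therefore break them into simpler parts. Call a hyperplane "$(\nu,\delta)$-flat" if it has a unit normal within $\delta$ of the unit vector $\nu$. A "$(\nu,\delta)$-sliver" is an $n$-dimensional convex polytope with at most $3n+2$ facets, all $(\nu,\delta)$-flat. Its vertices need not lie in $M$. A "bisection" is a formal sum $P-P'-P''$ of slivers, where a hyperplane divides $P$ into $P'$ and $P''$.

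**Theorem 8.** Fix $\nu$ and $\delta$.

a) A compactly supported integer function that is constant on the chambers of finitely many flat hyperplanes is a signed sum of slivers with at most $2n+1$ facets.

b) A formal signed sum of such slivers that vanishes as a function is a signed sum of bisections.

*Proof.* We follow Varchenko and Gelfand [VG]. Consider integer polynomials in variables $x_1,\dots,x_m$, with $x_i^2=x_i$, each standing for the indicator function of a half-space or for a constant $0$ or $1$. Call a polynomial "null" if it vanishes almost everywhere. We claim that in every dimension $n\ge0$:

i) every polynomial agrees almost everywhere with one of degree at most $n$;

ii) every null polynomial of degree at most $n$ is a sum of null polynomials, each in at most $n+1$ variables.

We use induction on $n$ and $m$. If $x_m$ is constant, or agrees with some earlier $x_i$ or $1-x_i$, substitute for it. This changes a monomial of degree at most $n$ by a null polynomial in at most $n+1$ variables. Otherwise the boundary $H$ of the $m$-th half-space differs from the others. Write $p=p_0+x_mp_1$, so that $p_1$ is the jump of $p$ across $H$.

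For i), $p_1$ agrees on $H$ with some $q$ of degree at most $n-1$. Then $p-x_mq$ has no jump across $H$, so it agrees with a polynomial in $x_1,\dots,x_{m-1}$, and induction applies.

For ii), $p_1$ is a sum of polynomials $q_k$ that are null on $H$, each in at most $n$ variables. Since $x_mq_k$ has no jump across $H$, it agrees with a polynomial $q_k'$ in the variables of $q_k$. Subtracting the null polynomials $x_mq_k-q_k'$ from $p$ removes $x_m$ and leaves degree at most $n$. This proves the claim.

Any bounded set lies in a simplex $\Lambda$ with flat facets: take a large simplex about the origin with no facet parallel to $\nu$, and stretch it along $\nu^\perp$. Part a) follows from i) on intersecting each monomial with $\Lambda$.

For b), write each sliver as a polynomial in its own half-spaces. By i) and ii), the given sum becomes a sum of null polynomials, each in at most $2n+1$ variables. Take $\Lambda$ containing all the slivers, and replace each monomial formally by its intersection with $\Lambda$. Bisections convert a polynomial in at most $2n+1$ variables into the sum of the chambers that these variables cut from $\Lambda$, weighted by its values. This sum is zero for a null polynomial, and it is $P$ for the polynomial of a sliver $P$. ∎

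We now apply the Flattening Theorem repeatedly, starting from $[K_0]-[\{0\}]$ and discarding zero caps. This gives finite generations of caps. In generation $\ell\ge1$ each spread has diameter less than $2^{-\ell}$ and lies in the spread of the parent. Choose an "axis" $\nu\in U(c)$ for each cap, and give its bodies the same axis. All descendants of $c$ have axes within $2^{-\ell}$ of $\nu$.

The two polytopes of a cap have the same face in every direction outside its spread. So an element of $I_{U(c)}$ jumps only across $(\nu,2^{-\ell})$-flat hyperplanes, and Theorem 8a) applies to it. For each body $y$ fix a formal sum $\langle y\rangle$ of slivers that represents it.

A "move" is plus or minus a bisection, or plus or minus a "shift" $P-\tau_tP$, where $P$ is a sliver and $t\in M$. An element of $JI_U$ is a sum of terms $(1-\tau_t)f$ with $f\in I_U$. Theorems 6, 7 and 8 therefore give, for each body $y$ of generation $\ell$, identities of formal sums
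$$\langle y\rangle=\sum\pm\Psi_\lambda\langle y'\rangle+\hbox{moves},\qquad \langle y\rangle=\sum\pm\langle y''\rangle+\hbox{moves}. \tag{14}$$
In the first there are at most $W$ bodies $y'$, all of the same cap as $y$. In the second the $y''$ are bodies of the children of that cap. All the slivers are $(\nu,2^{1-\ell})$-slivers.

We have no bound for the complexity of these identities, so we pass through the generations slowly. For large $j$ choose $\ell(j)\to\infty$, with $\ell(j+1)-\ell(j)\in\{0,1\}$, so that the following holds in all generations up to $\ell(j)+1$:

- each $\langle y\rangle$ and each identity (14) has at most $j$ terms;
- their slivers lie within distance $j$ of the origin;
- their shifts are by vectors of length at most $j$.

A "body of level $j$" is a body of generation $\ell(j)$, labelled with $j$. Put $\delta_j=2^{-\ell(j)}$. From now on $j$ is always sufficiently large.

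Let $y$ have level $j$. Use the first identity $j$ times in succession, and then the second if $\ell(j+1)>\ell(j)$. We obtain
$$\langle y\rangle=\sum\pm\Psi_\lambda^j\langle y'\rangle+\hbox{moves}, \tag{15}$$
where the $y'$, which we call the "successors" of $y$, have level $j+1$. By (8), this identity has
$$j^{O(1)}W^j\ \hbox{terms},\qquad j^{O(1)}\ \hbox{distinct slivers},\qquad\hbox{shifts of length}\ j^{O(1)}(2Q)^j. \tag{16}$$

## 4. Arrays and the construction of the cuts.

Let $y$ have level $j$ and axis $\nu$. Put
$$L=(3Q)^j,\qquad d=(n-1)(r-4). \tag{17}$$
Let $b_1,\dots,b_d$ be the vectors $(5L)^tu$, where $2\le t\le r-3$ and $u$ runs through an orthonormal basis of $\nu^\perp$. For $k\in\mathbb Z^d$ with all $|k_i|\le L$, the "cell" $k$ of $y$ is the closed ball of radius $L^{3/2}$ about $\sum k_ib_i$.

The centres lie in $\nu^\perp$. Comparing leading digits in base $5L$ shows that they are at least $12L^2$ apart. Since $L^{r-2}=(N/9)^j$, all cells lie within distance $\lambda^{-(j-1)}$ of the origin. In particular $\Psi_\lambda^j$ takes all the cells of a successor into the unit ball.

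An "array" for $y$ is a function that vanishes outside the cells of $y$, and in each cell is one of the following:

1) a signed sum of at most three $(\nu,2\delta_j)$-slivers lying in the cell;

2) a function $\pm\tau_t\Psi_\lambda^jF'$, where $F'$ is an array for a successor of $y$, and the unit ball about $t$ lies in the cell.

The recursion need not stop. An array is specified by a finitely branching tree of such descriptions. We give it the value $0$ on the compact set $X_\infty$ of points that lie in infinitely many nested cells.

**Theorem 9.** Every array is a $C^1$ step function of absolute value at most $3$.

*Proof.* The bound is clear. In each cell of type 1) in the tree, number the facets of the slivers with distinct labels from $1$ to $9n+6$. Let $X_i$ be the union of $X_\infty$ and all the facets with label $i$. Facets accumulate only on $X_\infty$. So $X_i$ is compact, and the array is locally constant off $\bigcup X_i$.

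Define a unit vector $\omega(x)$ for $x\in X_i$. On a facet it is the normal close to the corresponding axis. On $X_\infty$ it is the limit of the axes along the nested cells.

Two distinct points $x,x'\in X_i$ either lie on one facet, or lie in different cells of a single node of the tree. In the second case let the node have level $j$ and axis $\nu$, and let $s_j$ be the scale at which it appears. Then
$$|x-x'|\ge10s_jL^2,\qquad|\nu\cdot(x-x')|\le2s_jL^{3/2}, \tag{18}$$
and both $\omega(x)$ and $\omega(x')$ are within $3\delta_j$ of $\nu$. Hence
$$|\omega(x)-\omega(x')|\le6\delta_j,\qquad|\omega(x)\cdot(x-x')|\le(3\delta_j+L^{-1/2})\,|x-x'|. \tag{19}$$
In the first case both left sides are zero.

By (18), $j\to\infty$ as $|x-x'|\to0$. So $\omega$ is continuous, and $\omega(x)\cdot(x-x')=o(|x-x'|)$ uniformly on $X_i$. These are the hypotheses of Whitney's extension theorem [Whi], which gives a $C^1$ function $\Phi$ on $\mathbb R^n$ with $\Phi=0$ and $\nabla\Phi=\omega$ on $X_i$. Thus $X_i$ lies in the $C^1$ hypersurface $\{\Phi=0,\ \nabla\Phi\ne0\}$. ∎

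Next we choose translations that carry objects from cell to cell. Expand the coordinates of $\lambda^{j-1}b_i$ greedily in the powers $1,\lambda,\dots,\lambda^{j-1}$, with integer digits of size at most $N+1$. This gives $a_i\in M$ with
$$|a_i-b_i|\le\sqrt n,\qquad\mathrm{length}(\lambda^{j-1}a_i)=O((2Q)^j). \tag{20}$$
Write $a(k)=\sum k_ia_i$. To "place" a function at $k$ is to translate it by $a(k)$. A function supported within distance $2L$ of the origin then lies in cell $k$.

Let $e_1,\dots,e_d$ be the standard basis of $\mathbb Z^d$, and list $\mathcal G$ as $g_1,\dots,g_m$. The set of "steps", which is the same for all bodies, is
$$S=\{\pm qe_1,\ \pm qe_2:\ 1\le q\le m\}\cup\{\pm e_3,\dots,\pm e_d\}. \tag{21}$$
The vector of a step $s$ is $v_s=a(s)+g_q$ if $s=qe_1$ or $s=qe_2$ with $q>0$, and $v_s=a(s)$ otherwise. A "flow" is a family of functions $F=(F_s)_{s\in S}$, and
$$\mathrm{div}\,F=\sum_{s\in S}(1-\tau_{v_s})F_s. \tag{22}$$

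Suppose $s\in S$, and $t\in M$ has length $j^{O(1)}(2Q)^j$. We define a closed walk in $\mathbb Z^d$, the "$s$-loop of total $t$". Write $t-v_s-v_{-s}=g_{q_1}+\cdots+g_{q_h}$ with $h$ minimal. Let $e=e_2$ if $s$ is parallel to $e_1$, and $e=e_1$ otherwise. The steps of the walk are
$$s,\ q_1e,\ \dots,\ q_he,\ -q_he,\ \dots,\ -q_1e,\ -s. \tag{23}$$
Their vectors add up to $t$.

Consider one loop for each $s\in S$, all starting at the origin. Together they never take the same step from the same point twice. Indeed, the first and last steps run along coordinate axes and are all distinct as directed edges. The other steps run along the lines $s+\mathbb Ze$, which are distinct from one another and from the axes.

To "carry" a function $f$ round a loop, we add $\tau_uf$ to $F_{s'}$ at each step $s'$, where $u$ is the sum of the vectors of the preceding steps. The divergence telescopes to $(1-\tau_t)f$. When the walk is at $k$ we have $|u-a(k)|\le L$, because $h=o(L)$. So if $f$ is supported within distance $j$ of the origin, this copy lies in cell $k$. The same holds for loops starting at the points $k_z$ used below, with $f$ first placed at $k_z$.

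Finally we scatter the slivers of $y$. Write $\langle y\rangle=\sum_{i\ge1}\pm P_i$. Number its distinct slivers $1,2,\dots$, and let $p_i$ be the number of $P_i$. Place the $i$-th term at $p_ie_3+3ie_5$, and call the resulting formal sum $y^*$. It is an array for $y$, and so is each of its partial sums.

**Theorem 10.** For each body $y$ of sufficiently large level there is a flow $F(y)$ with $\mathrm{div}\,F(y)=y^*$, such that every $F_s(y)$, and also $F_{e_3}(y)-y^*$, is an array for $y$.

*Proof.* We first describe $F(y)$ in terms of the flows of its successors. These descriptions define all the flows at once, as trees. We then check the divergence.

By adding shifts we may replace each $\Psi_\lambda^j\langle y'\rangle$ in (15) by $\Psi_\lambda^jy'^*$. The bounds (16) persist, by (20) at level $j+1$. Thus
$$\langle y\rangle=\sum_zY_z, \tag{24}$$
where each $Y_z$ is a move or $\pm\Psi_\lambda^jy'^*$. Within each $Y_z$ every sliver has coefficient $0$ or $\pm1$. Extend the numbering of the slivers of $\langle y\rangle$ to all the slivers in (24). The numbers used are less than $L$.

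Call $(k_5,\dots,k_d)$ the "address" of $k$. Give each $z$ a "home" $k_z$ whose first four coordinates vanish and whose other coordinates are multiples of $3$ in $[0,L)$. We require the addresses to be distinct, and different from those used by $y^*$. There are $(L/3)^{d-4}$ addresses available, and this is enough by (16), since
$$d-4=(r-1)(n-2)+1,\qquad\hbox{so that}\quad(3Q)^{d-4}>W. \tag{25}$$
The flow $F(y)$ is the sum of three parts.

*Loops.* If $Y_z=\pm(P-\tau_tP)$, carry $\pm P$ round the $e_4$-loop of total $t$ starting at $k_z$. If $Y_z=\pm\Psi_\lambda^jy'^*$, let $v_s'$ be the step vectors of $y'$. For each $s\in S$, carry $\pm\Psi_\lambda^jF_s(y')$ round the $s$-loop of total $\lambda^jv_s'$ starting at $k_z$. These totals have length $O((2Q)^j)$ by (8) and (20). For a bisection, which is the zero function, do nothing. In each case the divergence is $Y_z$ placed at $k_z$, provided that $\mathrm{div}\,F(y')=y'^*$ for the successors.

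*Sorting.* Let $Y_z^{>p}$ be the part of $Y_z$ made of the slivers with number greater than $p$. For each $p\ge0$, add to $F_{e_3}$ the function $-Y_z^{>p}$ placed at $k_z+pe_3$. The divergence of the first two parts together then consists of the terms of all the $Y_z$, with a term of number $p$ placed at $k_z+pe_3$.

*Transport.* The difference between $y^*$ and this divergence consists, for each $p$, of copies of sliver number $p$ placed at points $k$ of the box
$$k_1=k_2=0,\qquad k_3=p,\qquad0\le k_4,\dots,k_d<L. \tag{26}$$
Their coefficients $\gamma(k)$ satisfy $|\gamma|\le1$ and vanish unless $k_4=0$. Their sum is zero, because (24) is an identity of formal sums.

Averaging $\gamma$ along the fourth coordinate requires a flux of at most $1$ on each edge of the box, and leaves a function bounded by $1/L$. Averaging along each remaining coordinate in turn requires a flux of at most $2$, and finally leaves zero. By the integrality theorem for network flows, $\gamma$ is the net outflow of an integer flux $\phi(k,e_i)$ with $|\phi|\le2$. For $i\ge4$, add to $F_{e_i}$ the sliver number $p$, multiplied by $\phi(k,e_i)$ and placed at $k$.

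We check that these prescriptions give arrays. Loops from different homes never meet, since a loop changes each coordinate of the address by at most $1$. Transport uses the steps $e_4,\dots,e_d$ only where $k_3\ge1$, and loops use them only where $k_3=0$. Sorting uses $e_3$ at the points $k_z+pe_3$, and loops use it only at $k_z$ and $k_z-e_3$.

So two contributions to one $F_s$ share a cell only when $s=e_3$ and the cell is the home of a term $\pm\Psi_\lambda^jy'^*$. Their sum there is
$$\pm\Psi_\lambda^j\big(F_{e_3}(y')-y'^*\big) \tag{27}$$
placed at $k_z$, which is of type 2). Also $F_{e_3}(y)$ and $y^*$ occupy cells with different addresses, so their difference is an array as well. All the required arrays are now defined.

Put $\epsilon(y)=y^*-\mathrm{div}\,F(y)$. By construction it is a signed sum of $j^{O(1)}W^j$ translates of functions $\Psi_\lambda^j\epsilon(y')$. Let $\epsilon_j$ be the largest $L^1$ norm of $\epsilon(y)$ at level $j$. Then
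$$\epsilon_j\le j^{O(1)}(W\lambda^n)^j\epsilon_{j+1}\le2^{-j}\epsilon_{j+1}, \tag{28}$$
because $W\lambda^n<(4n)^{n-2}N^{-2}<1/4$. On the other hand $\epsilon_j=O(\lambda^{-nj})$, by Theorem 9 and the bound on the supports. Iterating (28) gives $\epsilon_j=0$. ∎

*Proof of Theorem 5.* Fix a large $j$. By the Flattening Theorem, $D[K_0]$ differs from a signed sum of bodies $y$ of level $j$ by an element of $J$, apart from a null set. Elements of $J$ are removable, and so is each $y-y^*$. Each $y^*$ is removable by Theorems 9 and 10. ∎

## 5. Cuts of class $C^2$.

We now prove Theorem 3, so $n=3$. Two $C^2$ cuts may still meet in curves of infinite total length. However, if $\alpha$ denotes the angle between their tangent planes, then
$$\int\alpha\,ds<\infty, \tag{29}$$
the integral being over the curves where they meet transversally.

By compactness it is enough to prove this near a point of tangency. There both surfaces are graphs over the common tangent plane. If $u$ is the difference of the two functions, then $\alpha=O(|\nabla u|)$. Let $\chi\ge0$ be a smooth cutoff, and let $u_t$ be $u/t$ truncated to $[-1,1]$. As in the proof of Kato's inequality,
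$${1\over t}\int_{|u|<t}\chi|\nabla u|^2=-\int u_t\,\nabla\!\cdot(\chi\nabla u)\le\int|\nabla\!\cdot(\chi\nabla u)|. \tag{30}$$
By the coarea formula, the lower limit of the left side as $t\to0$ is at least $2\int\chi|\nabla u|\,ds$, taken over the regular part of $\{u=0\}$. This proves (29).

*Proof of Theorem 3.* Fix a unit vector $\eta$, and parametrize the unit circle of $\eta^\perp$ by its angle, as $\xi_\theta$. Let $F$ be a $C^2$ step function. Let $Y$ be the set of points $x$ at which the tangent planes of the cuts through $x$ all contain $\eta$ and are not all equal. For $x\in Y$ put
$$c_x(\theta)=\lim_{t\downarrow0}F(x+t\xi_\theta). \tag{31}$$
This limit exists, and is locally constant in $\theta$, wherever $\xi_\theta$ avoids those tangent planes.

Let $w_x(\theta)$ be $c_x(\theta)+c_x(\theta+\pi)$ minus its mean. If $\alpha(x)$ is the largest angle between two of the tangent planes, then $w_x$ is constant outside arcs of total length $O(\alpha(x))$. Hence $\|w_x\|_1=O(\alpha(x)\sup|F|)$, and by (29) we may define
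$$w(F)=\int_Yw_x\,ds\ \in L^1(\mathbb R/2\pi\mathbb Z). \tag{32}$$

This does not change when a redundant cut is added. At a point gained by $Y$, the old cuts have a single tangent plane, so $w_x=0$. At a point lost by $Y$, the new cut is transversal to a curve of intersection of two old ones, and there are only countably many such points.

It follows that $w$ is additive. It is invariant under translations and point reflections. So it takes the same value on polyhedra that are $C^2$-equidecomposable by these motions.

For a polyhedron, $w$ is a step function of $\theta$. Its jump at $\theta$ is a signed sum of the lengths of the edges parallel to $\eta$ that bound faces parallel to $\eta$ and $\xi_\theta$. The sign is the product of the side of the edge on which the face lies and the side of the face on which the solid lies. These sums are exactly Hadwiger's edge invariants. Hadwiger [Had] proved that they, the $\sigma_\xi$ and the volume determine a polyhedron up to equidecomposability by translations with plane cuts. This gives the first assertion.

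For a cube, $w=0$ for every $\eta$. For a regular tetrahedron with $\eta$ along an edge, exactly one edge contributes, so $w\ne0$. This gives the second. ∎

## 6. Applications to the Platonic and Archimedean polyhedra.

Table 3 of [CRS] lists the Dehn invariants of these solids, other than the two snubs. Most are nonzero. For unit edges the icosahedron, dodecahedron and icosidodecahedron have
$$60\langle3\rangle_5,\qquad-30\langle5\rangle_1,\qquad30\langle5\rangle_1-60\langle3\rangle_5. \tag{33}$$
With plane cuts the three together can be made into a cube, but no one or two of them can.

All three are centrally symmetric, so all their $\sigma_\xi$ vanish. By Theorem 2, each of them alone can be cut along finitely many $C^1$ surfaces and reassembled into a cube without turning any piece. By Theorem 3 this cannot be done along $C^2$ surfaces. The same holds for every centrally symmetric polyhedron with nonzero Dehn invariant, such as the octahedron and the cuboctahedron.

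The tetrahedron has no parallel faces, and in the truncated tetrahedron each hexagon is opposite a triangle of smaller area. For these two, translations do not suffice. By Theorem 1 they, and the two snubs, are still $C^1$-equidecomposable with cubes.

## 7. Smoother cuts with arbitrary motions.

The invariant (32) is attached to a fixed direction, and a rotation about that direction shifts its argument $\theta$. So our proof of Theorem 3 does not extend to the full group of motions. We also do not know whether the pieces in Theorem 1 can be made connected.

We leave one precise question open: are a regular tetrahedron and a cube of the same volume $C^2$-equidecomposable when all motions are allowed?
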